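\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar{\partial}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
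\DeclareMathOperator{\im}{Im}

\title[Failure of the anisotropic stable Bernstein theorem]{The stable Bernstein theorem fails for anisotropic minimal surfaces in $\bR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a complete, two-sided, stable anisotropic minimal immersion into $\bR^3$ that is not flat. The anisotropy is even, real analytic, and uniformly elliptic, and the surface has bounded curvature. Thus the stable Bernstein theorem, and the a priori area and curvature estimates for stable minimal surfaces, do not extend to general elliptic integrands.
\end{abstract}

\maketitle

\section{Introduction}

Estimates for minimal surfaces begin with control of their area. Anisotropic energies have no monotonicity formula~\cite{All74}, so lower and upper area bounds must be found by other means. The lower bounds are now well understood. De Philippis and Pigati~\cite{DP26} proved a Michael-Simon inequality for surfaces in $\bR^3$ and integrands near the area, and Firester and Tsiamis~\cite{FT26a} extended it to surfaces in every codimension. It has since been established in all dimensions~\cite{FT26b,DGPR26}, and it has led to an anisotropic Allard theorem~\cite{DFT26}.

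The natural source of upper bounds is stability. For the area functional in $\bR^3$, stability alone bounds the area of intrinsic balls and the curvature of a two-sided surface~\cite{Sch83}. The global form of these estimates is the stable Bernstein theorem of do Carmo-Peng, Fischer-Colbrie-Schoen, and Pogorelov~\cite{dCP79,FCS80,Pog81}: a complete, two-sided, stable minimal immersion into $\bR^3$ is flat. Its proofs do not use monotonicity, so one might expect it to hold for every elliptic integrand. This is known for graphs~\cite{Jen61}, under quadratic area growth~\cite{Whi91}, and for integrands $C^2$-close to the area~\cite{Lin90}; see also~\cite{CM02}. In $\bR^4$ there are counterexamples for some integrands~\cite{Mor91,MY24} and positive results near the area~\cite{CL23}. To our knowledge, the general problem in $\bR^3$ has remained open. We refer to~\cite{DD24,DeR26} for the role of such estimates in the anisotropic existence theory.

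We answer this question in the negative. An \textbf{anisotropy} is a positively one-homogeneous function $\Psi$ on $\bR^3$ that is smooth and positive away from the origin. Even anisotropies are the same as smooth positive integrands on the Grassmannian $\mathbb{G}(3,2)$. We call $\Psi$ \textbf{elliptic} if
\[
A_\Psi(\nu) := D^2\Psi(\nu)|_{\nu^\perp}
\]
is positive definite for every $\nu\in\bS^2$. Let $X:\Sigma\to\bR^3$ be an immersion with unit normal $\nu$ and shape operator $S=d\nu$. It is \textbf{$\Psi$-minimal}, or critical for $\int_\Sigma\Psi(\nu)$, if $\tr(A_\Psi(\nu)S)=0$. It is \textbf{stable} if, in addition, the second variation is non-negative (see~\cite{CL23}):
\begin{equation}\label{eqn:stable}
\int_\Sigma \la A_\Psi(\nu)\nabla^\Sigma\varphi,\nabla^\Sigma\varphi\rg-\tr\bigl(A_\Psi(\nu)S^2\bigr)\,\varphi^2\ \geq 0\qquad\text{for all }\varphi\in C_c^\infty(\Sigma).
\end{equation}

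\begin{theorem}\label{thm:main}
There exist an even, real analytic, elliptic anisotropy $\Psi$ and a complete, simply connected, stable $\Psi$-minimal immersion $X:\Sigma\to\bR^3$ with bounded second fundamental form and infinite total curvature. Such an immersion exists for every anisotropy in a $C^\infty$ neighborhood of $\Psi$.
\end{theorem}

By scaling, both of the local estimates mentioned above fail.

\begin{corollary}\label{cor:main}
For this $\Psi$ and every $C>0$, there is a stable $\Psi$-minimal immersed disk that is an intrinsic ball of radius $1$, has area greater than $C$, and satisfies $|S|>C$ at its center.
\end{corollary}

\begin{remark}
The Michael-Simon inequality and Allard's theorem hold for the anisotropy of Theorem~\ref{thm:main}, by the results cited above. Our surface is immersed, as in the classical theorem, and we do not claim that it is embedded or proper. We do not address the embedded case, or the anisotropies $C^1$-close to the area that are studied in~\cite{DP26,FT26a}.
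\end{remark}

\subsection{Strategy of the proof}

The second variation of a $\Psi$-minimal surface is determined by its Gauss map, as in the isotropic theory~\cite{BdC76}, and it is linear in $\Psi$. For the $\ell^\infty$ norm it becomes a quadratic form on the edges of a spherical cube, of the kind studied by Shenfeld and van Handel~\cite{SvH22}. This form is positive on functions that vanish on a set $P$ of four alternate vertices.

For a smooth anisotropy, points have zero capacity, so we need a mechanism that forces test functions to be small over $P$. In Section~\ref{section:anisotropies}, we round off the $\ell^\infty$ norm so that $A_\Psi$ has size $n^2$ on disks of radius about $2^{-n}$ around $P$. Suppose that a disk covers one of these with degree $d$ and contains two ends of the surface. Its fundamental group is then free of rank two, so its universal cover satisfies a Poincar\'e inequality with no boundary condition. This is the spectral gap of Kesten and Brooks~\cite{Kes59,Bro81}, and it gives stability when $d\ll n^2$.

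It remains to find a complete surface with such ends, which we do in Section~\ref{section:ends}. Its Gauss map is branched to order $d$ over $P$. A count of degrees shows that a periodic surface of this type has at most one end per branch point, while we need two. We therefore give up periodicity. In the hyperbolic disk, we place two ends at a distance about $s$ \emph{behind} each branch point, as seen from the origin. For large $s$, these two ends weigh less in Jensen's formula than the branch point does. The importance of this weighting is familiar from zero sets in Bergman spaces~\cite{Sei93}.

The Weierstrass equation of an anisotropy is only real-linear. To apply Jensen's formula, we turn its solutions into quasiregular maps by means of a generating pair in the sense of Bers~\cite{Ber53}. Our pair consists of anisotropic Scherk surfaces. The key estimate, Proposition~\ref{prop:pair}, bounds the resulting distortion independently of $n$, although $A_\Psi$ is unbounded as $n\to\infty$. Hence $s$ is independent of $n$, and we can take $d\leq Cn$. Section~\ref{section:proof} combines the two constructions.

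\section{Preliminaries}

On $\bS^2$, norms, gradients, and distances refer to the round metric, and $D_r(p)$ is a geodesic disk. We set
\[
P:=\tfrac1{\sqrt3}\{(1,1,1),(1,-1,-1),(-1,1,-1),(-1,-1,1)\},\qquad \rho(x):=\dist(x,P\cup-P).
\]
The set $P\cup -P$ consists of the vertices of a cube, and $\cN\subset\bS^2$ denotes the radial projection of its edges. Each edge of $\cN$ has length $\theta_0=\arccos\frac13<\frac\pi2$ and has exactly one endpoint in $P$. Also, $\rho\leq\arccos\frac1{\sqrt3}<1<\theta_0$.

A \textbf{branched map} is a map $\nu:\Sigma\to\bS^2$ that is non-constant and holomorphic for some complex structure on the connected surface $\Sigma$. We equip $\Sigma$ with the pullback of the round metric. A \textbf{test function} is a bounded, compactly supported function on $\Sigma$ that is locally Lipschitz away from the branch points and has finite Dirichlet integral. Writing $A^*:=(\tr A)I-A$ for the cofactor matrix, we define
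\[
\cQ_\Psi(\varphi):=\int_\Sigma\la A_\Psi^*\nabla\varphi,\nabla\varphi\rg-(\tr A_\Psi)\,\varphi^2,
\]
with the gradient and area element of the pullback metric. This expression is linear in $\Psi$. For functions on $\bS^2$, we use the same notation with $\nu$ the identity.

If $\nu$ is the Gauss map of a $\Psi$-minimal immersion, then $\cQ_\Psi(\varphi)$ equals the integral in~\eqref{eqn:stable}. Indeed, for $A=A_\Psi(\nu)$, the matrix $A^{1/2}SA^{1/2}$ is symmetric and trace-free, so its square is $|\det S|(\det A)I$. Thus $SAS=|\det S|A^*$. The claim follows because $\nabla^\Sigma\varphi=S\nabla\varphi$ and the Jacobian of $\nu$ is $|\det S|$.

The \textbf{fiber norm} of a test function $\varphi$ is
\[
\psi(x):=\Bigl(\sum_{y\in\nu^{-1}(x)}\varphi(y)^2\Bigr)^{1/2}.
\]
It is bounded, and locally Lipschitz outside a finite set. For every positive semidefinite $A$, the Cauchy-Schwarz inequality gives
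\begin{equation}\label{eqn:fiber}
\la A\nabla\psi,\nabla\psi\rg(x)\leq\sum_{y\in\nu^{-1}(x)}\la A\nabla\varphi,\nabla\varphi\rg(y)\qquad\text{for a.e. }x.
\end{equation}
In particular, $\psi\in H^1(\bS^2)$. The same construction applies along any local isometry of surfaces.

\subsection{Some elementary lemmas}

We need three inequalities of Poincar\'e type.

\begin{lemma}\label{lemma:net}
There are absolute constants $\eta,c_0,C>0$ such that every $\psi\in C^\infty(\bS^2)$ satisfies
\[
\sqrt2\int_{\cN}\bigl((\psi')^2-\psi^2\bigr)+\eta\int_{\bS^2}\bigl(|\nabla\psi|^2-2\psi^2\bigr)\geq c_0\|\psi\|_{H^1}^2-C\sum_{p\in P}\psi(p)^2.
\]
\end{lemma}
\begin{proof}
On an edge with endpoint $p\in P$, Wirtinger's inequality gives $\int(\psi')^2\geq(\frac{\pi}{2\theta_0})^2\int(\psi-\psi(p))^2$. Since $\frac\pi{2\theta_0}>1$, summing over the edges yields
\[
\int_\cN\bigl((\psi')^2-\psi^2\bigr)\geq c\int_\cN\psi^2-C\sum_{p\in P}\psi(p)^2.
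\]
Each component of $\bS^2\setminus\cN$ is compactly contained in an open hemisphere, so its first Dirichlet eigenvalue $\lambda$ exceeds $2$. Fix $\lambda'\in(2,\lambda)$. The compactness of the embeddings of $H^1(\bS^2)$ into $L^2(\bS^2)$ and $L^2(\cN)$ gives $\lambda'\int\psi^2\leq\int|\nabla\psi|^2+C\int_\cN\psi^2$. Hence
\[
\int_{\bS^2}\bigl(|\nabla\psi|^2-2\psi^2\bigr)\geq c\|\psi\|^2_{H^1}-C\int_\cN\psi^2 .
\]
The two estimates prove the lemma for small $\eta$.
\end{proof}

For $\sigma\in(0,\frac14)$ and an integer $n\geq1$, we write
\begin{equation}\label{eqn:j}
r_n:=2^{-n}\sigma,\qquad j(r):=\min\{n,\lfloor\log_2(2\sigma/r)\rfloor\}\quad\text{for }0<r<\sigma.
\end{equation}

\begin{lemma}\label{lemma:hardy}
There is an absolute constant $C_1$ such that, for $p\in P$ and $\psi\in H^1(D_\sigma(p))$,
\[
\frac1{\sigma^{2}}\int_{D_\sigma(p)}\psi^2\leq C_1\Bigl(\int_{D_\sigma(p)}j(\rho)^2|\nabla\psi|^2+\frac{1}{|\partial D_{r_n}|}\int_{\partial D_{r_n}(p)}\psi^2\Bigr).
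\]
\end{lemma}
\begin{proof}
Let $m(r)^2$ be the average of $\psi^2$ over $\partial D_r(p)$, and let $\cE$ be the first integral on the right. Then $\int_0^\sigma j^2(m')^2\,r\,dr\leq C\cE$. On $[r_n,\sigma)$ we have $j(r)\geq\frac12\log_2(2\sigma/r)$, so $\int_{r_n}^\sigma\frac{dr}{rj^2}\leq C$. On $(0,r_n)$ we use $j\geq1$. By the Cauchy-Schwarz inequality,
\[
|m(r)-m(r_n)|^2\leq C\cE\bigl(1+\log_+(r_n/r)\bigr)\qquad\text{for }0<r<\sigma.
\]
We conclude by integrating against $\sigma^{-2}r\,dr$.
\end{proof}

Let $\bD\subset\bC$ be the unit disk.

\begin{lemma}\label{lemma:cover}
Let $a,b\in\bD$ satisfy $|a|,|b|\leq1-\ve$ and $|a-b|\geq\ve$. Let $\widetilde W$ be the universal cover of $\overline\bD\setminus\{a,b\}$, with the flat metric. Then every $\varphi\in H^1(\widetilde W)$ with compact support, which may meet $\partial\widetilde W$, satisfies
\[
\int_{\partial\widetilde W}\varphi^2\leq C(\ve)\int_{\widetilde W}|\nabla\varphi|^2.
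\]
\end{lemma}
\begin{proof}
After a bi-Lipschitz map with constant depending on $\ve$, we may assume that $a,b=\pm\frac12$. Remove from $\overline\bD$ the open disks of radius $\frac14$ about these points. The preimage of the remaining set is a union of copies $Y_v$ of one compact connected Lipschitz domain, glued along arcs according to the edges $\{v,v'\}$ of the $4$-regular tree. Let $m_v$ be the average of $\varphi$ over $Y_v$. Only finitely many $m_v$ are non-zero. The adjacency operator of the tree has norm $2\sqrt3$~\cite{Kes59}. Together with the Poincar\'e inequality on $Y_v\cup Y_{v'}$, this gives
\[
(4-2\sqrt3)\sum_vm_v^2\leq\sum_{\{v,v'\}}(m_v-m_{v'})^2\leq C\int_{\widetilde W}|\nabla\varphi|^2.
\]
The lemma follows by summing the trace inequalities $\int_{\partial Y_v}\varphi^2\leq C\bigl(m_v^2+\int_{Y_v}|\nabla\varphi|^2\bigr)$.
\end{proof}

\subsection{Tools from complex analysis}

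We use the \emph{similarity principle}~\cite{Ber53,Vek62} in the following form. Suppose that $f\in W^{1,4}_{\rm loc}$ satisfies $|f_{\bar z}|\leq\kappa|f|$ on an open subset of $\bD$. Then $f=e^ug$, where $g$ is holomorphic and $u$ is continuous on $\overline\bD$ with $|u|\leq C\kappa$. Here $u$ is the Cauchy transform of $f_{\bar z}/f$, extended by zero.

We also use three facts about quasiconformal maps; see~\cite[Chapters 3 and 5]{AIM09}.
\begin{enumerate}[(a)]
\item A non-constant $K$-quasiregular map from a disk to the Riemann sphere factors as $g\circ h$, where $h$ is a $K$-quasiconformal map onto $\bD$ and $g$ is meromorphic. For continuous maps, finite sets are removable.
\item The $K$-quasiconformal self-maps of $\bD$ fixing $0$ form a compact family under uniform convergence on $\overline\bD$. They extend by reflection to $K$-quasiconformal self-maps of $\bC$.
\item There is an increasing function $\eta_K$ with $\eta_K(0^+)=0$ such that, for every $K$-quasiconformal self-map $h$ of $\bC$, the inequality $|x-y|\leq t|x-z|$ implies $|h(x)-h(y)|\leq\eta_K(t)|h(x)-h(z)|$.
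\end{enumerate}

\begin{lemma}\label{lemma:qc}
Let $h$ be a $K$-quasiconformal self-map of $\bD$ with $h(0)=0$.
\begin{enumerate}[(i)]
\item There is an $\ve_K>0$ such that, whenever $a,b\in\bD\setminus\{0\}$ lie on the same radius and $1-|b|\leq\ve_K(1-|a|)$, we have $\log\frac1{|h(b)|}\leq\frac14\log\frac1{|h(a)|}$.
\item If every point of $\bD$ lies within a fixed hyperbolic distance of a countable set $\cC$, then $\sum_{c\in\cC}(1-|h(c)|)=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $e=a/|a|$. For every $e'\in\partial\bD$ we have $|a-e|\leq|a-e'|$, so (c) gives $|h(a)-h(e)|\leq\eta_K(1)(1-|h(a)|)$. Applying (c) again,
\[
1-|h(b)|\leq|h(b)-h(e)|\leq\eta_K(\ve_K)\,\eta_K(1)\,(1-|h(a)|)\leq\tfrac18(1-|h(a)|)
\]
for small $\ve_K$. This proves $(i)$, because $\log\frac1t\geq1-t$ for $t>0$ and $\log\frac1t\leq2(1-t)$ for $\frac12\leq t\leq1$.

By (b) and M\"obius invariance, $h$ maps hyperbolic balls of a fixed radius into hyperbolic balls of a fixed radius. Hence $\bD$ is covered by balls of one radius centered on $h(\cC)$. The integral of $1-|z|$ against hyperbolic area is infinite over $\bD$, and it is at most $C(1-|h(c)|)$ over the ball centered at $h(c)$. This proves $(ii)$.
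\end{proof}

\subsection{The Weierstrass representation}

Let $\Psi$ be elliptic and write $A=A_\Psi$. Viewed as a Riemannian metric, $A$ determines a complex structure $J$ on the oriented sphere. We denote its canonical bundle by $K_J$. The use of this structure to study $\Psi$-minimal surfaces is classical, cf.~\cite{Jen61}; we derive the form that we need.

Let $M$ be a Riemann surface, let $\nu:M\to(\bS^2,J)$ be non-constant and holomorphic, and set $L:=K_M\otimes\nu^*K_J$. In holomorphic coordinates $z$ on $M$ and $\zeta$ on $(\bS^2,J)$, a section of $L$ has the form $\Phi=w\,dz\otimes d\zeta$. We associate with it the $\bR^3$-valued $1$-form
\[
\vartheta_\Phi:=\re\bigl(w\,\be(\nu)\,dz\bigr),\qquad\text{where }\ \be:=\nabla\zeta\in T\bS^2\otimes\bC\subset\bC^3 .
\]
This form does not depend on the coordinates.

\begin{lemma}\label{lemma:weierstrass}
There is a smooth real-linear bundle map $\cB:L\to\Lambda^{0,1}\otimes L$ such that $\vartheta_\Phi$ is closed if and only if
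\begin{equation}\label{eqn:CR}
\db\Phi=\cB\Phi.
\end{equation}
Moreover, the following hold.
\begin{enumerate}[(i)]
\item If $\Phi$ is a nowhere-vanishing solution, then $X=\int\vartheta_\Phi$ is a $\Psi$-minimal immersion of the universal cover of $M$ with Gauss map $\nu$. Its metric is comparable to $|w|^2|\be|^2|dz|^2$.
\item If $M=\bS^2$ and $\nu$ is the identity, then $|\cB|\leq C|A^{-1}||\nabla A|$.
\end{enumerate}
The constants depend only on a bound for the ratio of the two eigenvalues of $A$ at each point.
\end{lemma}
\begin{proof}
We have $\be\cdot\nu=0$ and $\be\cdot\nu_{\bar\zeta}=d\zeta(\partial_{\bar\zeta})=0$. Thus $\be_{\bar\zeta}$ is tangent to the sphere, and we can write $\be_{\bar\zeta}=\alpha\be+\gamma\bar\be$ with smooth $\alpha,\gamma$. Let $\zeta'$ be the derivative of $\zeta\circ\nu$ in $z$. The form $\vartheta_\Phi$ is closed exactly when
\[
0=\im\partial_{\bar z}(w\be)=\im\Bigl[\bigl(w_{\bar z}+\alpha\overline{\zeta'}w-\bar\gamma\zeta'\bar w\bigr)\be\Bigr].
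\]
Since $\re\be$ and $\im\be$ are independent, this means $w_{\bar z}=-\alpha\overline{\zeta'}w+\bar\gamma\zeta'\bar w$, which defines $\cB$. Its coefficients are smooth also at the branch points, so solutions are smooth.

For $(i)$, the vectors $\re\be,\im\be$ span $\nu^\perp$. They are orthogonal and of equal length for the metric $A^{-1}$. Thus $X$ is an immersion with normal $\nu$, and its metric is as claimed. Where $\zeta'\neq0$, the endomorphism $S^{-1}=dX\circ d\nu^{-1}$ corresponds to the bilinear form $\re\bigl((w/\zeta')\,d\zeta\otimes d\zeta\bigr)$, which is trace-free for the metric $A$. Hence $\tr(A^{-1}S^{-1})=0$. For $2\times2$ matrices, this is equivalent to $\tr(AS)=0$. The equation extends to the branch points by continuity.

For $(ii)$, the vector $\be_{\bar\zeta}$ is dual to the round covariant derivative of $d\zeta$ in the direction $\partial_{\bar\zeta}$. The corresponding derivative for the Levi-Civita connection of $A$ vanishes, because $\zeta$ is holomorphic. The two connections differ by a tensor of norm at most $C|A^{-1}||\nabla A|$, which gives the claim.
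\end{proof}

A section $\Phi=w\,d\zeta\otimes d\zeta$ over the sphere pulls back to the section $\nu^*\Phi=w\,\zeta'\,dz\otimes d\zeta$ of $L$. Since $\vartheta_{\nu^*\Phi}=\nu^*\vartheta_\Phi$, solutions pull back to solutions.

The bundle $K_J^2$ has degree $-4$. It therefore has a meromorphic section $q$ with simple poles at $P$ and no other zeros or poles, and $q$ is unique up to a constant. We call an elliptic anisotropy \textbf{$\Lambda$-regular} if it has the following two properties.
\begin{enumerate}
\item[(R1)] At each point of $\bS^2$, the ratio of the eigenvalues of $A$ is at most $\Lambda$.
\item[(R2)] There are continuous functions $\beta_1,\beta_2:\bS^2\to\bC\setminus\{0\}$ such that $\beta_1q$ and $\beta_2q$ solve~\eqref{eqn:CR} on $\bS^2\setminus P$, and $\tau:=\beta_2/\beta_1$ satisfies $|\tau|\leq\Lambda$ and $\im\tau\geq\Lambda^{-1}$.
\end{enumerate}
For the area functional we may take $(\beta_1,\beta_2)=(1,i)$, which gives a conjugate pair of surfaces with four Scherk-type ends.

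\section{A family of anisotropies}\label{section:anisotropies}

In this section, we construct anisotropies for which stability follows from an increasingly weak Poincar\'e inequality over $P$, while the constant $\Lambda$ stays fixed.

\begin{theorem}\label{thm:anisotropies}
There exist $\sigma\in(0,\frac14)$, $\Lambda<\infty$, and even elliptic anisotropies $\Psi_n$, $n\geq1$, such that every $\Psi$ in some $C^\infty$ neighborhood of $\Psi_n$ has the following properties.
\begin{enumerate}[(i)]
\item $\Psi$ is $\Lambda$-regular.
\item Let $\nu:\Sigma\to\bS^2$ be a branched map and let $\varphi$ be a test function with fiber norm $\psi$. If
\begin{equation}\label{eqn:pinning}
\frac1{|\partial D_{r_n}|}\int_{\partial D_{r_n}(p)}\psi^2\leq n^2\int_{\nu^{-1}(D_{r_n}(p))}|\nabla\varphi|^2\qquad\text{for every }p\in P,
\end{equation}
then $\cQ_\Psi(\varphi)\geq0$.
\end{enumerate}
\end{theorem}

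Let $\chi_\sigma\leq C\sigma^{-3}$ be a smooth probability density on $\mathrm{SO}(3)$ that depends only on the angle of rotation and is supported in angles less than $\sigma$. For $p\in P$ and $0<a<1$, let
\[
E_{p,a}(x):=\sqrt{|x|^2-(1-a^2)\la x,p\rg^2}.
\]
With $\eta$ from Lemma~\ref{lemma:net}, we define
\[
H(x):=\eta|x|+\int_{\mathrm{SO}(3)}\|R^{-1}x\|_{\ell^\infty}\,\chi_\sigma(R)\,dR,\qquad G_n:=\sum_{p\in P}\sum_{k=1}^nk2^{-k}E_{p,2^{-k}\sigma},
\]
and we set
\[
\Psi_n:=H+\delta G_n .
\]
The constants $\delta$ and $\sigma$ will be fixed in Proposition~\ref{prop:stability}. Each $\Psi_n$ is an even elliptic anisotropy and is invariant under the rotation group of the tetrahedron $P$. Its Wulff shape is the Minkowski sum of a rounded octahedron and finitely many flat ellipsoids.

\begin{lemma}\label{lemma:hessian}
There are absolute constants $c_1,C>0$ such that
\begin{equation}\label{eqn:G-bounds}
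0\leq A_{G_n}\leq C\rho^{-1}I\ \text{ on }\bS^2,\qquad A_{G_n}\geq c_1\sigma^{-1}j(\rho)^2I\ \text{ on }\{\rho<\sigma\}.
\end{equation}
Moreover, $A=A_{\Psi_n}$ satisfies, uniformly in $n$,
\begin{equation}\label{eqn:A-bounds}
|A^{-1}||A|\leq C(\sigma,\delta),\qquad|A^{-1}||\nabla A|\leq\frac{C(\sigma,\delta)}{\rho\log(e/\rho)}.
\end{equation}
\end{lemma}
\begin{proof}
At a point of $\bS^2$ at distance $t$ from $\{\pm p\}$, the function $E=E_{p,a}$ equals $(\sin^2t+a^2\cos^2t)^{1/2}$, which is at least $\max\{a,\sin t\}$. The eigenvalues of $A_E$ there are $E^{-1}$ and $a^2E^{-3}$. Since $E(x)=|Tx|$ for a linear map with $\|T\|\leq1$, we also have $|D^3E|\leq CE^{-2}$. Consequently,
\[
|A_E|\leq\frac{C}{a+t},\qquad|\nabla A_E|\leq\frac C{(a+t)^2},\qquad A_E\geq\frac ca\,I\quad\text{if }t\leq2a.
\]
The first bound in~\eqref{eqn:G-bounds} follows, because $\sum_kk2^{-k}=2$. Now suppose that $\rho<\sigma$ and write $j=j(\rho)$. For $k\leq j$ we have $\rho\leq2\cdot2^{-k}\sigma$, so $A_{G_n}\geq c\sigma^{-1}\sum_{k\leq j}k\,I$. This proves the second bound.

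If there are terms with $k>j$, then $j<n$ and $\rho>2^{-j}\sigma$. Therefore,
\begin{align*}
|A_{G_n}|&\leq \frac C\sigma\Bigl(\sum_{k\leq j}k+\sum_{k>j}k2^{j-k}\Bigr)\leq\frac{Cj^2}\sigma,\\
|\nabla A_{G_n}|&\leq\frac C{\sigma^2}\Bigl(\sum_{k\leq j}k2^k+\sum_{k>j}k2^{2j-k}\Bigr)\leq\frac{Cj2^j}{\sigma^2}.
\end{align*}
Since $H$ is smooth and independent of $n$, we obtain $|A^{-1}||A|\leq C(\sigma,\delta)$ and $|A^{-1}||\nabla A|\leq C(\sigma,\delta)2^j/j$. As $1\leq j\leq\log_2(2\sigma/\rho)$, this proves~\eqref{eqn:A-bounds} on $\{\rho<\sigma\}$. On $\{\rho\geq\sigma\}$ we have $A\geq\eta I$ and $|A|+|\nabla A|\leq C(\sigma,\delta)$.
\end{proof}

\subsection{Bounds for the second variation}

\begin{proposition}\label{prop:stability}
There are absolute constants $\delta,\sigma>0$ such that, for every $n$, the condition~\eqref{eqn:pinning} implies $\cQ_{\Psi_n}(\varphi)\geq\frac12c_0\int_\Sigma\varphi^2$.
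\end{proposition}
\begin{proof}
The $\ell^\infty$ norm is linear on the cone over each component of $\bS^2\setminus\cN$. Across the cone over $\cN$, its gradient jumps by $\sqrt2$ times the unit normal $\mathbf n$. Thus its distributional Hessian on the sphere is $\sqrt2\,\mathbf n\otimes\mathbf n$ times the length measure of $\cN$. By linearity, every $\psi\in C^\infty(\bS^2)$ satisfies
\[
\cQ_H(\psi)=\int_{\mathrm{SO}(3)}\Bigl[\sqrt2\int_{R\cN}\bigl((\psi')^2-\psi^2\bigr)+\eta\int_{\bS^2}\bigl(|\nabla\psi|^2-2\psi^2\bigr)\Bigr]\chi_\sigma(R)\,dR.
\]
We apply Lemma~\ref{lemma:net} to $\psi\circ R$. The image of $\chi_\sigma\,dR$ under $R\mapsto Rp$ is supported in $D_\sigma(p)$ and has density at most $C\sigma^{-2}$. Hence, for an absolute constant $C_2$,
\begin{equation}\label{eqn:QH}
\cQ_H(\psi)\geq c_0\|\psi\|_{H^1}^2-\frac{C_2}{\sigma^2}\sum_{p\in P}\int_{D_\sigma(p)}\psi^2.
\end{equation}
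By density, this holds for all $\psi\in H^1(\bS^2)$.

We have $\rho^{-1}\in L^{3/2}(\bS^2)$ and $H^1\subset L^6$. By~\eqref{eqn:G-bounds}, we can therefore fix an absolute $\delta>0$ such that $\delta\int(\tr A_{G_n})\psi^2\leq\frac12c_0\|\psi\|_{H^1}^2$ for all $\sigma$, $n$, and $\psi$. We then fix $\sigma\in(0,\frac14)$ with $c_1\delta\sigma^{-1}\geq2C_1C_2$.

Now let $\psi$ be the fiber norm of $\varphi$, and set
\[
\cE:=\sum_{p\in P}\int_{\nu^{-1}(D_\sigma(p))}j(\rho)^2|\nabla\varphi|^2.
\]
On $D_{r_n}(p)$ we have $j(\rho)=n$. Thus Lemma~\ref{lemma:hardy}, \eqref{eqn:fiber}, and~\eqref{eqn:pinning} give $\sigma^{-2}\sum_p\int_{D_\sigma(p)}\psi^2\leq2C_1\cE$. Using~\eqref{eqn:fiber}, \eqref{eqn:QH}, and~\eqref{eqn:G-bounds}, we obtain
\begin{align*}
\cQ_H(\varphi)&\geq\cQ_H(\psi)\geq c_0\|\psi\|^2_{H^1}-2C_1C_2\,\cE,\\
\delta\,\cQ_{G_n}(\varphi)&\geq c_1\delta\sigma^{-1}\cE-\tfrac12c_0\|\psi\|_{H^1}^2.
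\end{align*}
Adding these proves the proposition, because $\int_{\bS^2}\psi^2=\int_\Sigma\varphi^2$.
\end{proof}

From now on, $\delta$ and $\sigma$ are fixed.

\subsection{Bounds for the generating pair}

The next estimate uses the symmetry of $\Psi_n$ and the square integrability of the second bound in~\eqref{eqn:A-bounds}.

\begin{proposition}\label{prop:pair}
There is a $\Lambda_0$ such that $\Psi_n$ is $\Lambda_0$-regular for every $n$.
\end{proposition}
\begin{proof}
Property (R1) is the first bound in~\eqref{eqn:A-bounds}. We prove (R2) in three steps, with constants independent of $n$.

\emph{Step 1: The space of solutions.} The section $\beta q$ solves~\eqref{eqn:CR} if and only if
\begin{equation}\label{eqn:beta}
\db\beta=\cB(\beta q)/q.
\end{equation}
The right-hand side is real-linear in $\beta$, with coefficients bounded by $C|\cB|\in L^\infty$. The operator $\db:W^{1,4}(\bS^2;\bC)\to L^4(\bS^2;\Lambda^{0,1})$ is surjective with kernel $\bC$, so it has real index $2$. Equation~\eqref{eqn:beta} is a compact perturbation of it. Hence the space $\cS\subset W^{1,4}$ of solutions has real dimension at least $2$.

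Given a non-zero $\beta\in\cS$, we solve $\db u=\db\beta/\beta$, where the quotient is set to zero on $\{\beta=0\}$. Then $e^{-u}\beta$ is holomorphic, hence constant. After adding a constant to $u$, we have
\begin{equation}\label{eqn:exp}
\beta=e^u,\qquad u\in W^{1,4}(\bS^2;\bC),\qquad|\db u|\leq C|\cB|.
\end{equation}
In particular, $\beta$ has no zeros. Thus evaluation at any point is an isomorphism $\cS\to\bC$. This step applies to every elliptic anisotropy.

\emph{Step 2: A Harnack inequality.} Lemma~\ref{lemma:weierstrass}$(ii)$ and~\eqref{eqn:A-bounds} give
\[
|\db u|\leq \frac{C}{\rho\log(e/\rho)},
\]
and the right-hand side belongs to $L^2(\bS^2)$. By Stokes' theorem, $\partial u$ and $\db u$ have the same $L^2$ norm for the conformal structure $J$. In view of (R1), it follows that $\int_{\bS^2}|\nabla u|^2\leq C$.

Fix $x$ with $\rho(x)>0$ and rescale $D_{\rho(x)/2}(x)$ to unit size. In a round conformal coordinate, $u$ then satisfies $|u_{\bar z}-\mu u_z|\leq C$ for a coefficient with $|\mu|\leq k<1$, and its Dirichlet integral is bounded. The interior H\"older estimate for the Beltrami equation~\cite[Chapter 5]{AIM09}, whose constants depend only on $k$, bounds the oscillation of $u$ on $D_{\rho(x)/4}(x)$.

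Let $R$ be the rotation by $\frac{2\pi}3$ about a point of $P\cup-P$ nearest to $x$. The circular arc from $x$ to $Rx$ about this axis has length at most $C\rho(x)$. Along it we have $\rho\geq c\rho(x)$, because $\max\rho<\theta_0$. Covering the arc by a bounded number of the disks above, we obtain
\begin{equation}\label{eqn:harnack}
|\beta(Rx)|\leq C|\beta(x)|\qquad\text{for every }\beta\in\cS.
\end{equation}

\emph{Step 3: Symmetry.} The rotation $R$ preserves $\Psi_n$ and $P$, so it acts on solutions by pullback. By the uniqueness of $q$, we have $R^*q=\lambda q$ with $\lambda^3=1$. The action on $\cS$ is therefore $\beta\mapsto\beta^R:=\lambda\,\beta\circ R$, and it is orthogonal for the inner product $\re\int_{\bS^2}\beta\overline{\beta'}$.

This action is not the identity. Indeed, $R$ fixes a point of $-P$, where $\beta q$ is finite and non-zero, and $R$ multiplies the fiber of $K_J^2$ there by $e^{\pm4\pi i/3}$. Since $R^3=1$, it acts on the plane $\cS$ as a rotation by $\pm\frac{2\pi}3$.

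Consequently, if $\beta,\beta'\in\cS$ are unit vectors, then $\beta'=a\beta+b\beta^R$ for real $a,b$ with $|a|,|b|\leq2$. By~\eqref{eqn:harnack}, we have $|\beta'(x)|\leq C|\beta(x)|$. This holds whenever $\rho(x)>0$, hence everywhere by continuity. For an orthonormal basis $(\beta_1,\beta_2)$ and $\tau=\beta_2/\beta_1$, we conclude that
\[
C^{-1}\leq|a+b\tau|\leq C\qquad\text{whenever }a,b\in\bR\text{ and }a^2+b^2=1.
\]
Thus $|\tau|\leq C$ and $|\im\tau|\geq C^{-1}$. Changing the sign of $\beta_2$ if necessary gives (R2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anisotropies}]
We set $\Lambda:=2\Lambda_0$ and fix $n$. Suppose that $\Psi^{(i)}\to\Psi_n$ in $C^\infty$. The complex structures converge smoothly, and we can normalize the sections $q^{(i)}$ so that they converge locally uniformly on $\bS^2\setminus P$. By Step~1 above, \eqref{eqn:beta} for $\Psi^{(i)}$ has solutions $\beta_1^{(i)},\beta_2^{(i)}$ that agree with $\beta_1,\beta_2$ at a fixed point. By~\eqref{eqn:exp}, they are bounded in $W^{1,4}$. Every subsequential uniform limit solves~\eqref{eqn:beta} for $\Psi_n$ and is determined by its value at that point. Hence $\beta_k^{(i)}\to\beta_k$ uniformly, and $\Psi^{(i)}$ is $\Lambda$-regular for large $i$. This proves $(i)$.

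If $(1-\ve)A_{\Psi_n}\leq A_\Psi\leq(1+\ve)A_{\Psi_n}$, then
\[
\cQ_\Psi(\varphi)\geq(1-\ve)\cQ_{\Psi_n}(\varphi)-2\ve\,\bigl(\max\tr A_{\Psi_n}\bigr)\int_\Sigma\varphi^2.
\]
For small $\ve=\ve(n)$, property $(ii)$ follows from Proposition~\ref{prop:stability}.
\end{proof}

\section{Complete surfaces with prescribed ends}\label{section:ends}

We give $\bD$ the hyperbolic metric of curvature $-1$ and write $B_s(z)$ for its balls. For $d\geq3$, we tile $\bD$ by equilateral triangles with angles $\frac{2\pi}{3d}$, with the origin at the center of a triangle. We also tile the round sphere by the four equilateral triangles with vertices in $P$, whose angles are $\frac{2\pi}3$. Mapping one hyperbolic triangle conformally onto a spherical one and reflecting, we obtain a branched covering
\[
\pi_d:\bD\to\bS^2 .
\]
Its branch points are the vertices $\cC:=\pi_d^{-1}(P)$, each of local degree $d$. It is the quotient map of a cocompact group $\Gamma$ of hyperbolic isometries.

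A set $Z\subset\bD$ is \textbf{$s$-admissible} if $Z=\bigcup_{c\in\cC}\{z_c,z_c'\}$, where $z_c$ and $z_c'$ lie on one geodesic ray from $c$, at distances $s$ and $s+1$ from $c$.

\begin{theorem}\label{thm:ends}
For every $\Lambda$, there is an $s=s(\Lambda)\geq1$ with the following property. Let $\Psi$ be $\Lambda$-regular, and let $d$ be such that the balls $B_{s+2}(c)$, $c\in\cC$, are disjoint. Then there exist an $s$-admissible set $Z$, a closed discrete set $Z'\supset Z$ in $\bD$, and a complete $\Psi$-minimal immersion of the universal cover of $\bD\setminus Z'$ that has bounded second fundamental form and Gauss map induced by $\pi_d$.
\end{theorem}

The essential point is that $s$ depends only on $\Lambda$. We first solve~\eqref{eqn:CR} on large disks, with prescribed poles and a lower bound on the boundary. Jensen's formula shows that these solutions become very small at the origin. Their minimum is then attained far from the boundary, and we rescale at the minimum to obtain a complete metric.

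Let $M$ be the disk $\bD$ with the complex structure for which $\pi_d:M\to(\bS^2,J)$ is holomorphic. By (R1), the identity map $\bD\to M$ is $\Lambda$-quasiconformal. The group $\Gamma$ acts holomorphically on $M$ and on $L$, and it preserves~\eqref{eqn:CR}. We fix a smooth $\Gamma$-invariant conformal metric $g_M$ on $M$. Together with the round metric of $\bS^2$, it defines a $\Gamma$-invariant norm on $L$. By cocompactness, $g_M$ is complete, and $|\cB|$ and $|d\pi_d|$ are bounded.

Let $\Phi_k:=\pi_d^*(\beta_kq)$ for $k=1,2$. These sections solve~\eqref{eqn:CR} on $M\setminus\cC$ and have no zeros. Near a point of $\cC$ we may take $\zeta=z^d$, so that $\zeta^{-1}d\zeta\otimes d\zeta$ pulls back to $d\cdot z^{-1}dz\otimes d\zeta$. Hence $\Phi_k$ has a simple pole at each point of $\cC$. Here and below, a simple zero or pole means $z^{\pm1}$ times a continuous non-vanishing factor.

\subsection{Solutions on large disks}

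Let $Z^0$ be the $s$-admissible set whose rays point directly away from the origin. We write $\Omega_r:=\{|z|<r\}$. We only consider radii $r<1$ for which $\Omega_r$ meets $\cC$ and $\partial\Omega_r$ avoids $\cC\cup Z^0$.

\begin{lemma}\label{lemma:boundary-problem}
There is a solution $\Phi^r$ of~\eqref{eqn:CR} on $\Omega_r\setminus Z^0$, continuous up to $\partial\Omega_r$, that has no zeros, has a simple pole at each point of $Z^0\cap\Omega_r$, and satisfies $|\Phi^r|=|\Phi_1|$ on $\partial\Omega_r$.
\end{lemma}
\begin{proof}
The set $\overline\Omega_r$ is a smoothly bounded disk in $M$. Choose a meromorphic section $\Phi_0$ of $L$ near it, with simple poles at $Z^0\cap\Omega_r$ and no other zeros or poles. For $u\in C(\overline\Omega_r;\bC)$, let $Tu$ be the solution of
\[
\db(Tu)=\frac{\cB(e^u\Phi_0)}{e^u\Phi_0}\ \text{ in }\Omega_r,\qquad\re Tu=\log\frac{|\Phi_1|}{|\Phi_0|}\ \text{ on }\partial\Omega_r,\qquad\im Tu(0)=0.
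\]
This solution is the sum of a Cauchy transform and a holomorphic function with prescribed real boundary values. The right-hand side of the equation is bounded independently of $u$, and it depends continuously on $u$ in $L^\infty$. Thus $T$ is continuous, and its image is bounded in $C^{1/2}(\overline\Omega_r)$. Schauder's theorem gives a fixed point $u$, and we take $\Phi^r:=e^u\Phi_0$.
\end{proof}

\begin{proposition}\label{prop:jensen}
If $s=s(\Lambda)$ is large enough, then $|\Phi^r(0)|\to0$ as $r\uparrow1$.
\end{proposition}
\begin{proof}
Away from $\cC\cup Z^0$, we write $\Phi^r=a\Phi_1+b\Phi_2$ with real functions $a,b$, and we set $\omega:=a+ib$. Then $\Phi^r/\Phi_1=a+\tau b$, where we write $\tau$ for $\tau\circ\pi_d$. By (R2),
\begin{equation}\label{eqn:omega}
C(\Lambda)^{-1}|\omega|\leq|\Phi^r/\Phi_1|\leq C(\Lambda)|\omega|.
\end{equation}
All three sections solve the real-linear equation~\eqref{eqn:CR}, so $\db a+\tau\db b=0$. Equivalently,
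\[
(1-i\tau)\,\db\omega+(1+i\tau)\,\overline{\partial\omega}=0.
\]
By (R2), the ratio $|1+i\tau|/|1-i\tau|$ is at most some $k(\Lambda)<1$. Together with (R1), this shows that $\omega$ is $K$-quasiregular for the standard complex structure of $\bD$, with $K=K(\Lambda)$.

The function $\Phi^r/\Phi_1$ has simple zeros at $\cC\cap\Omega_r$ and simple poles at $Z^0\cap\Omega_r$. The maps $a+ib\mapsto a+\tau b$ preserve orientation and vary continuously over $\overline\Omega_r$. Hence $\omega$ has the same zeros and poles, with the same winding numbers. We factor $\omega=g\circ h_r$, where $h_r:\Omega_r\to\bD$ is $K$-quasiconformal with $h_r(0)=0$. The meromorphic function $g$ has simple zeros at the points $h_r(c)$, $c\in\cC\cap\Omega_r$, simple poles at the points $h_r(z)$, $z\in Z^0\cap\Omega_r$, and no others. It is continuous up to $\partial\bD$, where $0<|g|\leq C(\Lambda)$ by~\eqref{eqn:omega}. Since $0\notin\cC\cup Z^0$, Jensen's formula gives
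\begin{equation}\label{eqn:jensen}
\log|\omega(0)|\leq C(\Lambda)-\sum_{c\in\cC\cap\Omega_r}\log\frac1{|h_r(c)|}+\sum_{z\in Z^0\cap\Omega_r}\log\frac1{|h_r(z)|}.
\end{equation}

We choose $s\geq1$ with $2e^{-s}\leq\ve_K$, for the constant of Lemma~\ref{lemma:qc}. Suppose that $z\in\{z_c,z_c'\}$ belongs to $\Omega_r$. Then $c$ belongs to $\Omega_r$ and lies on the same radius as $z$. If $t$ is the hyperbolic distance from $0$ to $c$, then
\[
\frac{r-|z|}{r-|c|}\leq\frac{1-|z|}{1-|c|}\leq\frac{e^t+1}{e^{t+s}+1}\leq2e^{-s}.
\]
We apply Lemma~\ref{lemma:qc}$(i)$ to $h_r(r\,\cdot)$. It shows that the term of $z$ in~\eqref{eqn:jensen} is at most one quarter of the term of $c$. There are at most two such $z$ for each $c$, so
\[
\log|\omega(0)|\leq C(\Lambda)-\frac12\sum_{c\in\cC\cap\Omega_r}\bigl(1-|h_r(c)|\bigr).
\]
Every sequence $r\uparrow1$ has a subsequence along which $h_r$ converges locally uniformly to a $K$-quasiconformal self-map of $\bD$. By Fatou's lemma and Lemma~\ref{lemma:qc}$(ii)$, the last sum tends to infinity. The proposition now follows from~\eqref{eqn:omega}.
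\end{proof}

\subsection{Passing to the limit}

In this subsection, constants may depend on $\Psi$ and $d$, but not on $r$.

\begin{proof}[Proof of Theorem~\ref{thm:ends}]
The reciprocal $f_r:=1/\Phi^r$ is a section of $L^{-1}$. It is continuous on $\overline\Omega_r$, belongs to $W^{1,4}_{\rm loc}(\Omega_r)$, and vanishes on $Z^0\cap\Omega_r$. It solves
\begin{equation}\label{eqn:reciprocal}
\db f=-f^2\,\cB(1/f),
\end{equation}
where the right-hand side is set to zero when $f=0$. This right-hand side is continuous in $f$ and bounded by $C|f|$. The equation is invariant under $\Gamma$ and under multiplication of $f$ by positive constants.

The section $1/\Phi_1$ is continuous and $\Gamma$-invariant, so $|f_r|\leq C$ on $\partial\Omega_r$. Let $m_r$ be the maximum of $|f_r|$ on $\overline\Omega_r$, attained at a point $x_r$. Proposition~\ref{prop:jensen} shows that $m_r\to\infty$. Choose $\gamma_r\in\Gamma$ such that the points $\gamma_rx_r$ stay in a compact set. We pass to a sequence $r\uparrow1$ along which they converge to a point $x$, and we translate $f_r$, $\Omega_r$, and $x_r$ by $\gamma_r$, keeping the same notation.

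We claim that the hyperbolic distance from $x$ to $\partial\Omega_r$ tends to infinity. Otherwise, along a subsequence, $\partial\Omega_r$ meets a fixed ball $B_R(x)$. Let $U:=B_{R+1}(x)$. For $r$ near $1$, the circle $\partial\Omega_r$ contains an arc joining $B_R(x)$ to $\partial U$. By Beurling's projection theorem~\cite[Chapter III]{GM05}, the harmonic measure of $U\cap\partial\Omega_r$ in $U\cap\Omega_r\subset M$, seen from $x_r$, is at least a fixed $\theta>0$. We fix a holomorphic coordinate and a holomorphic frame of $L^{-1}$ near $\overline U$. By the similarity principle, $|f_r|$ is uniformly comparable on $U\cap\Omega_r$ to the modulus of a holomorphic function. The two-constants theorem then gives
\[
m_r=|f_r(x_r)|\leq Cm_r^{1-\theta}.
\]
This contradicts $m_r\to\infty$ and proves the claim.

The sections $f_r/m_r$ are thus defined on domains that exhaust $M$. They are bounded by $1$ and solve~\eqref{eqn:reciprocal}, so they are bounded in $W^{1,4}_{\rm loc}$. A subsequence converges locally uniformly to a solution $f$ on $M$ with $|f|\leq1=|f(x)|$. The sets $\gamma_rZ^0$ are $s$-admissible. By a diagonal argument, we may assume that their rays converge at every $c\in\cC$. Hence $f$ vanishes on an $s$-admissible set $Z$.

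By the similarity principle, the zero set $Z'$ of $f$ is discrete, and $|f|\leq C|z|$ in a holomorphic coordinate centered at any zero. On $M\setminus Z'$, the section $\Phi:=1/f$ solves~\eqref{eqn:CR} and satisfies $|\Phi|\geq1$. Lemma~\ref{lemma:weierstrass} gives a $\Psi$-minimal immersion of the universal cover of $M\setminus Z'$, whose metric is comparable to $|\Phi|^2g_M$.

A path of finite length for $|\Phi|^2g_M$ has finite $g_M$-length, so it converges to a point of $M$. This point cannot lie in $Z'$, because $|\Phi|\geq c|z|^{-1}$ near such a point. Therefore, the immersion is complete. Finally, $|S|\leq C|d\pi_d|/|\Phi|\leq C$.
\end{proof}

\section{Proof of the main theorem}\label{section:proof}

We take $\sigma,\Lambda$ from Theorem~\ref{thm:anisotropies} and $s=s(\Lambda)$ from Theorem~\ref{thm:ends}. In this section, constants may depend on $\sigma$ and $s$, but not on $n$. We first choose $d$ so that admissible sets lie over the disks $D_{r_n}(p)$.

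\begin{lemma}\label{lemma:degree}
For every $n\geq1$, there is an integer $3\leq d\leq Cn$ such that $\pi_d(B_{s+2}(c))\subset D_{r_n}(\pi_d(c))$ for every $c\in\cC$.
\end{lemma}
\begin{proof}
Let $p=\pi_d(c)$, and let $\xi_p$ be a stereographic coordinate of the round sphere with a zero at $p$ and a pole at $-p$. The altitudes of the hyperbolic triangles tend to infinity with $d$. Hence, for $d\geq d_0(s)$, the triangles with vertex $c$ cover $B_{s+3}(c)$. They are mapped to the three spherical triangles with vertex $p$, while $-p$ is the center of the fourth. Thus $\xi_p\circ\pi_d$ is holomorphic on $B_{s+3}(c)$ and bounded there by an absolute constant. It vanishes to order $d$ at $c$, so the Schwarz lemma gives
\[
|\xi_p\circ\pi_d|\leq C\Bigl(\frac{\tanh\frac{s+2}2}{\tanh\frac{s+3}2}\Bigr)^{d}\qquad\text{on }B_{s+2}(c).
\]
Since $r_n=2^{-n}\sigma$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
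Let $n$ be large, to be chosen below, and let $\Psi$ belong to the neighborhood of $\Psi_n$ given by Theorem~\ref{thm:anisotropies}. Even polynomials are dense among the even functions in $C^\infty(\bS^2)$, so this neighborhood contains an even, real analytic, elliptic anisotropy in its interior. It therefore suffices to construct the surface for $\Psi$.

We take $d$ from Lemma~\ref{lemma:degree}. For $p\in P$, the set $\pi_d^{-1}(D_{r_n}(p))$ is a disjoint union of disks $W_c$, one for each $c\in\pi_d^{-1}(p)$. Each $W_c$ has a conformal coordinate $\xi:W_c\to\bD$, for the standard complex structure, in which $\xi_p\circ\pi_d$ is a constant multiple of $\xi^d$. By Lemma~\ref{lemma:degree}, we have $B_{s+2}(c)\subset W_c$, so these balls are disjoint. Theorem~\ref{thm:ends} now provides sets $Z\subset Z'$ and a complete $\Psi$-minimal immersion of the universal cover $\Sigma$ of $\bD\setminus Z'$, with bounded second fundamental form. Its Gauss map $\nu$ covers almost every point of $\bS^2$ infinitely often, so the total curvature is infinite.

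It remains to prove stability. We apply the Schwarz-Pick lemma to the inclusions $B_{s+2}(c)\subset W_c\subset\bD$. In the hyperbolic metric of $W_c$, the first inclusion shows that $z_c$ and $z_c'$ lie within distance $C(s)$ of $c$. The second shows that they are at distance at least $1$ from each other. Hence $a=\xi(z_c)$ and $b=\xi(z_c')$ satisfy the hypothesis of Lemma~\ref{lemma:cover} for some $\ve=\ve(s)$.

Let $\varphi\in C_c^\infty(\Sigma)$ have fiber norm $\psi$ on $\bS^2$. Since $\Sigma$ is simply connected, its projection to $\bD$ lifts to the universal cover of $\bD\setminus\{z_c,z_c'\}$. Let $\varphi_c$ be the fiber norm of $\varphi$ along this lift. The part of this cover lying over $\overline W_c$ is the universal cover $\widetilde W_c$ of $\overline W_c\setminus\{z_c,z_c'\}$. The angle along $\partial D_{r_n}(p)$ is $d$ times the argument of $\xi$, and the Dirichlet integral is conformally invariant. Lemma~\ref{lemma:cover} and~\eqref{eqn:fiber} therefore give
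\begin{align*}
\frac1{|\partial D_{r_n}|}\int_{\partial D_{r_n}(p)}\psi^2&=\frac d{2\pi}\sum_{c\in\pi_d^{-1}(p)}\int_{\partial\widetilde W_c}\varphi_c^2\,|d\xi|\\
&\leq Cd\sum_{c\in\pi_d^{-1}(p)}\int_{\widetilde W_c}|\nabla\varphi_c|^2\leq C_3\,n\int_{\nu^{-1}(D_{r_n}(p))}|\nabla\varphi|^2.
\end{align*}
The constant $C_3$ depends only on $\sigma$ and $s$. We choose $n\geq C_3$. Then~\eqref{eqn:pinning} holds for every $\varphi$, and Theorem~\ref{thm:anisotropies}$(ii)$ gives $\cQ_\Psi(\varphi)\geq0$. This is the stability inequality~\eqref{eqn:stable}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The surface of Theorem~\ref{thm:main} is complete and simply connected, with Gauss curvature $\det S\leq0$. Its intrinsic balls are therefore disks. Fix a point $x$ with $S(x)\neq0$, and let $\ell(R)$ be the length of the boundary of the intrinsic ball $B^\Sigma_R(x)$. By the Gauss-Bonnet theorem,
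\[
\ell'(R)=2\pi+\int_{B^\Sigma_R(x)}|\det S|\longrightarrow\infty\qquad\text{as }R\to\infty.
\]
Hence $R^{-2}\operatorname{Area}(B_R^\Sigma(x))\to\infty$, and also $R\,|S(x)|\to\infty$. Dilations preserve $\Psi$-minimality and stability. For large $R$, the dilation of $B_R^\Sigma(x)$ by $R^{-1}$ is the required disk.
\end{proof}

\end{document}
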